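\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}

\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{motiv}{Motivation}

\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\cH{\mathcal{H}}
\def\cX{\mathcal{X}}
\def\PMP{\operatorname{PMP}}
\def\Prob{\operatorname{Prob}}
\def\law{\operatorname{law}}
\def\Ext{\operatorname{Ext}}
\def\Ind{\operatorname{Ind}}
\def\Res{\operatorname{Res}}
\def\SL{\operatorname{SL}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Probability algebras with a group action]{Probability algebras with a group action need not have a model companion}
\author{Claude}
\date{Autonomous unpublished manuscript}

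\subjclass[2020]{Primary 03C66, 37A15; Secondary 03C10, 37A20, 46L05}


\begin{abstract}
The theory of probability algebras with an action of a countable group $\Gamma$ is known to have a model companion when $\Gamma$ is amenable, free or, more generally, approximately treeable. It has been asked whether this holds for every $\Gamma$. We show that it does not. There is no model companion if $\Gamma$ contains a product of two nonamenable groups, such as $F_2\times F_2$, or if $\Gamma$ is a lattice in a semisimple linear Lie group of real rank at least two. We also prove that the existence of a model companion is invariant under measure equivalence. Our main estimate shows in addition that the full $C^*$-algebra of $F_2\times F_2$ does not have the local lifting property.
\end{abstract}

\maketitle

\section{Introduction}
Since the discovery of ACFA \cite{CH}, a recurring question in model theory has been whether the existentially closed models of a theory with automorphisms form an elementary class. Kikyo and Shelah \cite{KS} proved that the strict order property rules this out for a single automorphism. Laskowski and Pal \cite[Theorems 2.6 and 3.2]{LP} examined the reason, and it takes a very concrete form in their treatment of ordered abelian groups. Suppose $a>0$, $\sigma(a)=qa$ and $1<r<q$. An eigenvector $\sigma(y)=ry$ can be adjoined between $a$ and $c$ if $c$ lies above the whole orbit of $a$. It cannot be adjoined if $c$ is reached in finitely many steps, as one sees by iterating $\sigma$ and comparing two exponential rates. A model companion would have to tell these two situations apart by a finite amount of quantifier-free information, which is impossible.

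Probability algebras are stable, and for them all results so far have been positive. For a countable group $\Gamma$, let $\PMP_\Gamma$ be the continuous theory of probability algebras with an action of $\Gamma$ by automorphisms. A model companion exists for $\Gamma=\Z$ \cite{BBHU} and, more generally, for amenable groups (see \cite{BHI}). Berenstein, Henson and Ibarluc\'ia \cite{BHI} obtained one for free groups. Goldbring, Seward and Tucker-Drob \cite{GST} characterized its existence by an open mapping property, and verified that property for all approximately treeable groups. These papers leave open whether $\PMP_\Gamma$ has a model companion for every $\Gamma$. To our knowledge, no counterexample was known.

In this paper we answer the question negatively, by a method that resembles the eigenvector argument of \cite{LP}. The analogue of the equation $\sigma(y)=ry$ is $f(gx)=\omega(g,x)f(x)$, where $f$ and $\omega$ take values in the unit circle. It can be solved in an extension of the action whenever $\omega$ is a cocycle. We construct functions $\omega_n$ that fail to be cocycles only on smaller and smaller sets, so that the equation can be solved in the limit. The difficulty, which has no counterpart in the ordered setting, is that a solution is allowed to err on a set of small measure. We must therefore show that at every finite stage, and in every extension, the error is bounded below by one and the same constant.

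Section 2 is preparatory. It formulates the obstruction (Theorem \ref{obstruction}) and shows that the existence of a model companion passes to measure equivalence subgroups (Theorem \ref{ME}). The first rests on the criterion of \cite{GST}, which we reprove in the form we need. The second uses a variant of Epstein's coinduction \cite{Ep}.

Section 3 is the main part of the paper. There we prove that $\PMP_\Gamma$ has no model companion if $\Gamma$ contains a product of two nonamenable groups (Theorem \ref{main}). The uniform bound again comes from iterating and comparing two exponential rates. The operators involved are built from expanders and Pauli matrices. Expanders were used by Ioana \cite{Io1, Io2} to show that $F_2\times F_2$ is not stable in permutations or in the Hilbert--Schmidt norm, and systems of Pauli matrices are familiar from quantum rigidity tests \cite{NV}. What we need is a spectral gap that holds in \emph{all} representations of the twisted relations (Proposition \ref{gap}), and this appears to be new.

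In Section 4 we obtain the uniform bound in a second way, from property (T), following an idea of Nicoara, Popa and Sasyk \cite{NPS} and of Ioana, Spaas and Wiersma \cite{ISW}. Together, the two methods cover all higher rank lattices (Theorem \ref{lattices}). In the appendix we deduce from Proposition \ref{gap} that $C^*(F_2\times F_2)$ does not have the local lifting property.

\section{An Obstruction to the Model Companion}
All groups other than Lie groups are countable, $F_k$ is the free group of rank $k$, and $\T$ is the unit circle. By an \emph{action} we mean a measure-preserving action on a standard probability space. We refer to \cite{BBHU} for continuous logic.

\subsection{Laws and their extensions}
For a compact metrizable space $A$, let $\Gamma$ act on $A^\Gamma$ by $(ga)(h)=a(hg)$. Let $\Prob_\Gamma(A^\Gamma)$ be the space of invariant probability measures, with the weak$^*$ topology. Given an action on $X$, the \emph{law} of a measurable map $\alpha:X\to A$ is the distribution of $(\alpha(hx))_{h\in\Gamma}$. The law of a finite partition in a model of $\PMP_\Gamma$ is defined in the same way.

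\begin{defn}
Let $A$ and $B$ be finite. For $\mu\in\Prob_\Gamma(A^\Gamma)$, let $\Ext(\mu)$ be the nonempty compact convex set of all $\lambda\in\Prob_\Gamma((A\times B)^\Gamma)$ that project to $\mu$. For a continuous function $\varphi:(A\times B)^\Gamma\to\R$, put
$$v_\varphi(\mu):=\min\Big\{\int\varphi\,d\lambda \;:\; \lambda\in\Ext(\mu)\Big\}.$$
\end{defn}

\begin{rmk}\label{ec}
The theory $\PMP_\Gamma$ is inductive. So every model embeds in an existentially closed (e.c.) one, and a model companion exists exactly when the e.c.\ models form an elementary class. Models can be amalgamated by relatively independent joinings. It follows that $M$ is e.c.\ if and only if, for all finite $A,B$ and every $A$-indexed partition $\alpha$ in $M$, the measures $\law(\alpha,\beta)$ are dense in $\Ext(\law\alpha)$, where $\beta$ ranges over the $B$-indexed partitions in $M$.
\end{rmk}

The next theorem is the open mapping criterion of \cite{GST} in dual form.

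\begin{thm}\label{criterion}
$\PMP_\Gamma$ has a model companion if and only if $v_\varphi$ is continuous for all finite $A,B$ and all continuous $\varphi$.
\end{thm}
\begin{proof}
Assume that there is a model companion, and let $\mu_n\to\mu$. Choose e.c.\ models $M_n$ with partitions $\alpha_n$ of law $\mu_n$. For a nonprincipal ultrafilter $\mathcal U$, the ultraproduct $M$ of the $M_n$ is e.c., and $\alpha=(\alpha_n)$ has law $\mu$. Every partition in $M$ is represented by a sequence of partitions. By Remark \ref{ec},
$$v_\varphi(\mu)=\inf_\beta\int\varphi\,d\law(\alpha,\beta)=\lim_{\mathcal U}\,\inf_{\beta_n}\int\varphi\,d\law(\alpha_n,\beta_n)=\lim_{\mathcal U}v_\varphi(\mu_n).$$
As $\mathcal U$ is arbitrary, $v_\varphi$ is continuous.

Conversely, assume that every $v_\varphi$ is continuous. If $\mu_n\to\mu$, then any limit point of the sets $\Ext(\mu_n)$ in the Hausdorff metric is compact and convex, and the minimum of $\int\varphi$ on it is $v_\varphi(\mu)$ for every $\varphi$. By the Hahn--Banach theorem it equals $\Ext(\mu)$. Thus $\Ext$ is continuous for the Hausdorff metric, and so the density condition of Remark \ref{ec} is preserved by ultraproducts. Elementary substructures of e.c.\ models are e.c. The e.c.\ models are therefore closed under ultraproducts and ultraroots, and form an elementary class.
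\end{proof}

We will need compact alphabets, and a fixed action in the background.

\begin{lem}\label{upgrade}
Suppose that $\PMP_\Gamma$ has a model companion. Let $\Gamma$ act on $(Z,\zeta)$, let $A,B$ be compact metrizable, and let $\varphi\in L^1(Z;C((A\times B)^\Gamma))$ be real-valued. For an invariant measure $\mu$ on $Z\times A^\Gamma$ projecting to $\zeta$, let $v_\varphi(\mu)$ be the infimum of $\int\varphi\,d\lambda$ over the invariant measures $\lambda$ on $Z\times(A\times B)^\Gamma$ projecting to $\mu$. If $\mu_n,\mu$ are such measures and $\int\psi\,d\mu_n\to\int\psi\,d\mu$ for all $\psi\in L^1(Z;C(A^\Gamma))$, then $v_\varphi(\mu_n)\to v_\varphi(\mu)$.
\end{lem}
\begin{proof}
We have $|v_\varphi-v_{\varphi'}|\le\|\varphi-\varphi'\|_{L^1}$. So we may assume that $\varphi(z,\cdot)=\varphi_{p(z)}$, where $p$ maps $Z$ to a finite set $P$. Given $\varepsilon>0$, choose $\delta>0$ such that moving all coordinates by at most $\delta$ changes each $\varphi_i$ by at most $\varepsilon$. Choose Borel maps $q:A\to A_0$ and $q':B\to B_0$, onto finite subsets of $A$ and $B$, that move points by at most $\delta$. We can arrange that $q$ is continuous at $a(1)$ for $\mu$-almost all $(z,a)$. Let $\bar\mu_n$ and $\bar\mu$ be the laws of $(z,a)\mapsto(p(z),q(a(1)))$ under $\mu_n$ and $\mu$. Then $\bar\mu_n\to\bar\mu$.

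Define $\bar\varphi$ on $(P\times A_0\times B_0)^\Gamma$ by $\bar\varphi(i,a,b)=\varphi_{i(1)}(a,b)$. An extension of $\mu_n$ pushes forward to an extension of $\bar\mu_n$. An extension of $\bar\mu_n$, joined relatively independently with $\mu_n$ over $\bar\mu_n$, gives an extension of $\mu_n$. In both cases the integrals of $\varphi$ and $\bar\varphi$ differ by at most $\varepsilon$. Hence $|v_\varphi(\mu_n)-v_{\bar\varphi}(\bar\mu_n)|\le\varepsilon$, and likewise for $\mu$. Now apply Theorem \ref{criterion}.
\end{proof}

\subsection{Eigenfunctions}
We now describe the equation that will be solvable only in the limit.

\begin{defn}
A \emph{multiplier} for an action of $\Gamma$ on $X$ is a measurable map $\omega:\Gamma\times X\to\T$. It lifts to every extension $Y$ of $X$, where it defines unitaries $W_g$ on $L^2(Y)$ by
$$(W_gf)(gy)=\omega(g,y)f(y).$$
A sequence $(X_n,\omega_n)$ of actions with multipliers is \emph{asymptotically flat} if, for all $g,h\in\Gamma$,
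$$\int_{X_n}|\omega_n(g,hx)\,\omega_n(h,x)-\omega_n(gh,x)|\,dx\longrightarrow0.$$
It is \emph{uniformly frustrated} if there are a finite set $S\subseteq\Gamma$ and $\varepsilon>0$ such that $\max_{s\in S}\|W_sf-f\|\ge\varepsilon\|f\|$ for every $n$, every extension $Y$ of $X_n$ and every $f\in L^2(Y)$.
\end{defn}

\begin{thm}\label{obstruction}
If $\Gamma$ admits an asymptotically flat, uniformly frustrated sequence, then $\PMP_\Gamma$ has no model companion.
\end{thm}
\begin{proof}
Let $A=\T^\Gamma$ and $B=\T$. For $a\in A^\Gamma$, write $a(h)_g$ for the $g$-th coordinate of $a(h)$. Let $\mu_n$ be the law of $x\mapsto(\omega_n(g,x))_{g\in\Gamma}$. Passing to a subsequence, we may assume that $\mu_n\to\mu$. Consider
$$\varphi(a,b):=\sum_{s\in S}|b(s)-a(1)_s\,b(1)|^2.$$

\textbf{Claim:} (1) $v_\varphi(\mu)=0$, and (2) $v_\varphi(\mu_n)\ge\varepsilon^2$ for all $n$.

By flatness, $\mu$-almost every $a$ satisfies $a(h)_g\,a(1)_h=a(1)_{gh}$ for all $g,h$. For such $a$, the solutions $b\in\T^\Gamma$ of the system
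$$b(gh)=a(h)_g\,b(h)\qquad(g,h\in\Gamma)$$
are exactly the functions $b(h)=\tau\,a(1)_h$ with $\tau\in\T$. Choose $\tau$ according to Haar measure. The shift by $k\in\Gamma$ carries the circle of solutions for $a$ to that for $ka$, and commutes with multiplication by scalars. So we obtain an invariant extension of $\mu$ on which $\varphi$ vanishes. This proves (1).

For (2), let $\lambda$ be an invariant extension of $\mu_n$, and let $Y$ be its relatively independent joining with $X_n$ over $\mu_n$. Then $f=b(1)$ is a unit vector in $L^2(Y)$, and $\int\varphi\,d\lambda=\sum_{s\in S}\|W_sf-f\|^2\ge\varepsilon^2$.

The claim and Lemma \ref{upgrade}, with $Z$ a point, show that there is no model companion.
\end{proof}

\subsection{Measure equivalence}
The last result of this section lets us pass from one example to many.

\begin{defn}
A group $\Lambda$ is a \emph{measure equivalence subgroup} (in short, ME subgroup) of $\Gamma$ if $\Gamma$ and $\Lambda$ have commuting, free, measure-preserving actions on a standard $\sigma$-finite measure space $\Omega$, both with Borel fundamental domains, such that the domain for $\Gamma$ has finite positive measure.
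\end{defn}

\begin{rmk}\label{MEexamples}
We will use the following standard examples.
\begin{itemize}
\item[(a)] Every subgroup of $\Gamma$ is an ME subgroup (take $\Omega=\Gamma$).
\item[(b)] If $\Gamma$ is a lattice in a Lie group $G$, then every discrete subgroup of $G$ is an ME subgroup of $\Gamma$ (take $\Omega=G$).
\item[(c)] $F_2$ is an ME subgroup of every nonamenable group $\Gamma$. Indeed, by Gaboriau and Lyons \cite{GL}, the orbit relation of the Bernoulli shift on $[0,1]^\Gamma$ contains that of a free action of $F_2$. Take $\Omega$ to be the larger relation.
\item[(d)] If $\Lambda_i$ is an ME subgroup of $\Gamma_i$ for $i=1,2$, then $\Lambda_1\times\Lambda_2$ is an ME subgroup of $\Gamma_1\times\Gamma_2$.
\end{itemize}
\end{rmk}

\begin{thm}\label{ME}
If $\PMP_\Gamma$ has a model companion and $\Lambda$ is an ME subgroup of $\Gamma$, then $\PMP_\Lambda$ has a model companion. In particular, the existence of a model companion is invariant under measure equivalence.
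\end{thm}
\begin{proof}
Replacing $\Omega$ by $\Omega\times[0,1]$ and rescaling, we may assume that $\Omega$ has no atoms and that the fundamental domain $D$ for $\Gamma$ has measure $1$. Let $(Z,\zeta)$ be the Poisson process on $\Omega/\Lambda$, with its measure-preserving action of $\Gamma$. We view $z\in Z$ as a countable $\Lambda$-invariant subset of $\Omega$. The expected size of $z\cap D$ is $1$. A Borel linear order on $D$ enumerates each of the finite sets $z\cap h^{-1}D$, for $h\in\Gamma$.

Let $C$ be a finite set. A point of $Z\times(C^\N)^\Gamma$ determines a coloring $u:z\to C$, in which the $i$-th point of $z\cap h^{-1}D$ receives the $i$-th color listed at $h$. The surplus colors are ignored. This correspondence is $\Gamma$-equivariant. For $p\in z$, define $u_p\in C^\Lambda$ by $u_p(l)=u(lp)$.

Given an invariant measure $\theta$ on $Z\times(C^\N)^\Gamma$ projecting to $\zeta$, define a probability measure $\Res\theta$ on $C^\Lambda$ by
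$$\int\psi\,d\Res\theta:=\int\sum_{p\in z\cap D}\psi(u_p)\,d\theta.$$
The right side does not change if $D$ is replaced by another fundamental domain $D'$ for $\Gamma$. To see this, cut $D'$ into the pieces $D'\cap\gamma D$ and translate them into $D$. Since $lD$ is such a domain for each $l\in\Lambda$, and $u_{lp}=lu_p$, the measure $\Res\theta$ is $\Lambda$-invariant.

Given $\nu\in\Prob_\Lambda(C^\Lambda)$, define $\Ind\nu$ as follows. Sample $z$, color its $\Lambda$-orbits independently so that each $u_p$ has distribution $\nu$, and choose the surplus colors independently and uniformly. This measure is $\Gamma$-invariant, and $\Res\Ind\nu=\nu$. For fixed $z$, the conditional distribution of the colors depends continuously on $\nu$. So $\nu_n\to\nu$ implies $\Ind\nu_n\to\Ind\nu$ in the sense of Lemma \ref{upgrade}.

Now let $A,B$ be finite and let $\varphi$ be continuous on $(A\times B)^\Lambda$. Taking $C=A\times B$, put $\tilde\varphi:=\sum_{p\in z\cap D}\varphi(u_p)$. This function is as in Lemma \ref{upgrade}, for the alphabets $A^\N$ and $B^\N$. Both $\Res$ and $\Ind$ commute with the projection $A\times B\to A$. Hence
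$$v_{\tilde\varphi}(\Ind\mu)=v_\varphi(\mu)\qquad\mbox{for all }\mu\in\Prob_\Lambda(A^\Lambda),$$
where $\Res$ gives the inequality $\ge$ and $\Ind$ gives the inequality $\le$. By Lemma \ref{upgrade}, $v_\varphi$ is continuous, and Theorem \ref{criterion} applies to $\Lambda$.
\end{proof}

\section{Products of Nonamenable Groups}
This section is devoted to the following theorem.

\begin{thm}\label{main}
If $\Gamma$ contains a direct product of two nonamenable groups, then $\PMP_\Gamma$ has no model companion. In particular, $\PMP_{F_2\times F_2}$ has no model companion.
\end{thm}

\begin{motiv}
Let two walkers move on the same large finite graph, and let their moves anticommute when they use the same edge and commute otherwise. Single steps then almost always commute. For two walks whose length $k$ is a large multiple of the number of edges, however, the sign looks like a random entry of a Hadamard matrix. This produces cancellation that is exponential in $k$, at a rate independent of the size of the graph. An almost invariant vector allows only a much slower rate. We now make this precise.
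\end{motiv}

\subsection{Twisted pairs}
Let $F$ be the free group on a set $S$ of six generators. We fix a family of \emph{expanders}, that is, a constant $c>0$ and finite $F$-sets $X$ of unbounded size such that
\begin{equation}\label{expander}
\sum_{x\in X,\,s\in S}(g(sx)-g(x))^2\ge c\sum_{x\in X}(g(x)-\bar g)^2
\end{equation}
for every $g:X\to\R$, where $\bar g$ is the mean of $g$. For example, one may take $X=\SL_3(\Z/p\Z)$ with the six elementary matrices \cite{Lu}.

For such an $X$, put $n=|X|$, $E=X\times S$ and $d=|E|=6n$. We think of $(x,s)\in E$ as an edge from $x$ to $sx$. Let $L=(\Z/2\Z)^E$, with basis $(e_{x,s})$ and the standard pairing $z\cdot z'\in\Z/2\Z$. For $w\in F$ and $x\in X$, let $[w,x]\in L$ record the edges used an odd number of times by the path that $w$ traces from $x$. Formally,
$$[s,x]=e_{x,s},\qquad [ww',x]=[w,w'x]+[w',x].$$
In particular, $[w^{-1},wx]=[w,x]$.

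\begin{defn}
A \emph{twisted pair} over $X$ consists of a Hilbert space $\cH=\bigoplus_{x,y\in X}\cH_{x,y}$ and two unitary representations $U,V$ of $F$ on $\cH$ such that, for all $w,v\in F$ and $x,y\in X$,
$$U_w\cH_{x,y}=\cH_{wx,y},\qquad V_v\cH_{x,y}=\cH_{x,vy},$$
and
\begin{equation}\label{twist}
V_vU_w=(-1)^{[w,x]\cdot[v,y]}\,U_wV_v\quad\mbox{on }\cH_{x,y}.
\end{equation}
We write $\xi_{x,y}$ for the component of $\xi\in\cH$ in $\cH_{x,y}$.
\end{defn}

\begin{prop}\label{gap}
There is $\varepsilon>0$ such that, for every sufficiently large $X$ in the family, every twisted pair over $X$ and every unit vector $\xi\in\cH$,
$$\max_{s\in S}\,\max\big(\|U_s\xi-\xi\|,\|V_s\xi-\xi\|\big)>\varepsilon.$$
\end{prop}

The proof requires two lemmas about the lazy random walk on $F$, whose step distribution is
$$\nu:=\tfrac12\delta_1+\tfrac1{24}\sum_{s\in S}(\delta_s+\delta_{s^{-1}}).$$
For an orthogonal or unitary representation $\pi$ of $F$, the operator $\pi(\nu)=\sum_w\nu(w)\pi(w)$ satisfies $0\le\pi(\nu)\le1$ and
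\begin{equation}\label{energy}
\langle(1-\pi(\nu))\xi,\xi\rangle=\tfrac1{24}\sum_{s\in S}\|\pi(s)\xi-\xi\|^2.
\end{equation}

The first lemma says that the parity vector of a long walk is well spread out. Its proof contains an easy case of the Cheeger inequality for signed graphs (compare \cite{Tr}).

\begin{lem}\label{spread}
There is a positive integer $K$, depending only on $c$, with the following property. If $X$ is sufficiently large, $k=Kd$, and $w$ has distribution $\nu^{*k}$, then
$$\Pr\big([w,x]=z\big)\le2^{-0.6d}\qquad\mbox{for all }x\in X\mbox{ and }z\in L.$$
\end{lem}
\begin{proof}
For $b\in L$, define a representation of $F$ on $\R^X$ by $\pi_b(w)\delta_x=(-1)^{b\cdot[w,x]}\delta_{wx}$, and let $T_b=\pi_b(\nu)$. Fix $\delta>0$ with $(16+384/c)\delta\le1/100$.

\textbf{Claim:} At most $2^{0.3d}$ vectors $b\in L$ satisfy $\|T_b\|>1-\delta$.

Let $b$ be such a vector. By (\ref{energy}), there is $f:X\to\R$ with $\sum_xf(x)^2=n$ and
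\begin{equation}\label{signed}
\sum_{(x,s)\in E}\big(f(sx)-(-1)^{b(x,s)}f(x)\big)^2\le24\delta n.
\end{equation}
Write $f(x)=(-1)^{\tau(x)}g(x)$, where $g=|f|$ and $\tau:X\to\Z/2\Z$. Each term of (\ref{signed}) is at least $(g(sx)-g(x))^2$. So (\ref{expander}) gives $\sum_x(g(x)-\bar g)^2\le24\delta n/c$. It follows that $\bar g^2\ge1-24\delta/c$, and hence $\bar g\ge3/4$. Therefore $g(x)<1/2$ holds for at most $384\delta n/c$ points $x$.

If $b(x,s)\ne\tau(x)+\tau(sx)$ and $g(x)\ge1/2$, then the corresponding term of (\ref{signed}) is $(g(sx)+g(x))^2\ge1/4$. There are at most $96\delta n$ such edges. Altogether, $b(x,s)\ne\tau(x)+\tau(sx)$ holds for at most
$$96\delta n+6\cdot384\delta n/c=(16+384/c)\,\delta d\le d/100$$
edges. There are $2^n=2^{d/6}$ choices for $\tau$. There are at most $2^{0.1d}$ sets of at most $d/100$ edges, since the binary entropy of $1/100$ is less than $0.1$. This proves the claim.

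Choose $K$ with $(1-\delta)^K\le1/2$. The expectation of $(-1)^{b\cdot[w,x]}$ is $\langle T_b^k\delta_x,\mathbf 1\rangle$, which has absolute value at most $\sqrt n\,\|T_b\|^k$. By Fourier inversion on $L$ and the claim,
$$\Pr([w,x]=z)\le2^{-d}\sum_{b\in L}\sqrt n\,\|T_b\|^k\le\sqrt n\,\big(2^{-d}+2^{-0.7d}\big).$$
For large $n$, this is at most $2^{-0.6d}$.
\end{proof}

The second lemma turns this into cancellation in an arbitrary twisted pair.

\begin{lem}\label{cancel}
Let $X$ and $k=Kd$ be as in Lemma \ref{spread}. For a twisted pair over $X$, put $M=U(\nu)$ and $N=V(\nu)$. Then $\|N^kM^k\|\le2^{-d/10}$.
\end{lem}
\begin{proof}
Let $w$ and $v$ be independent with distribution $\nu^{*k}$, and let $\xi,\eta\in\cH$. By (\ref{twist}),
$$\langle N^kM^k\xi,\eta\rangle=\E\,\langle V_vU_w\xi,\eta\rangle=\E\sum_{x,y}(-1)^{[w,x]\cdot[v,y]}\,\langle V_v\xi_{x,y},U_w^{-1}\eta\rangle.$$
We have $V_v\xi_{x,y}=(V_v\xi)_{x,vy}$ and $[v,y]=[v^{-1},vy]$. So, renaming $vy$ as $y$, we get $\langle N^kM^k\xi,\eta\rangle=\sum_{x,y}I_{x,y}$, where
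$$I_{x,y}:=\E\Big[(-1)^{[w,x]\cdot[v^{-1},y]}\,\big\langle(V_v\xi)_{x,y},(U_w^{-1}\eta)_{x,y}\big\rangle\Big].$$
The point of this rearrangement is that the first vector depends only on $v$, and the second only on $w$.

Fix $x$ and $y$. For $z\in L$, define
$$\xi^z:=\E\big[\mathbf 1_{[v^{-1},y]=z}\,(V_v\xi)_{x,y}\big],\qquad\eta^z:=\E\big[\mathbf 1_{[w,x]=z}\,(U_w^{-1}\eta)_{x,y}\big].$$
By independence, $I_{x,y}=\sum_{z,z'\in L}(-1)^{z\cdot z'}\langle\xi^z,\eta^{z'}\rangle$. Since $v^{-1}$ also has distribution $\nu^{*k}$, Lemma \ref{spread} and the Cauchy--Schwarz inequality give
$$\sum_z\|\xi^z\|^2\le2^{-0.6d}\,\E\|(V_v\xi)_{x,y}\|^2,\qquad\sum_z\|\eta^z\|^2\le2^{-0.6d}\,\E\|(U_w^{-1}\eta)_{x,y}\|^2.$$
The Hadamard matrix $((-1)^{z\cdot z'})$ is $2^{d/2}$ times an orthogonal matrix, so it has norm $2^{d/2}$ on $\ell^2(L;\cH)$. Hence
$$|I_{x,y}|\le2^{-d/10}\,\big(\E\|(V_v\xi)_{x,y}\|^2\big)^{1/2}\big(\E\|(U_w^{-1}\eta)_{x,y}\|^2\big)^{1/2}.$$
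Summing over $x,y$ and using Cauchy--Schwarz once more, we obtain $|\langle N^kM^k\xi,\eta\rangle|\le2^{-d/10}\|\xi\|\|\eta\|$.
\end{proof}

It remains to compare rates.

\begin{proof}[Proof of Proposition \ref{gap}]
Define $\beta\in(0,1)$ by $(1-\beta)^{2K}=2^{-1/20}$, and let $\varepsilon=\sqrt\beta/2$. These numbers do not depend on $X$. Let $P$ and $Q$ be the spectral projections of $M$ and $N$ for the interval $[1-\beta,1]$. By the spectral theorem, $P=M^kP'$ and $Q=Q'N^k$ for operators $P',Q'$ of norm at most $(1-\beta)^{-k}$. Lemma \ref{cancel} now yields
$$\|QP\|\le(1-\beta)^{-2Kd}\,2^{-d/10}=2^{-d/20}.$$

Suppose that a unit vector $\xi$ is moved by at most $\varepsilon$ by all $U_s$ and $V_s$. By (\ref{energy}),
$$\beta\|\xi-P\xi\|^2\le\langle(1-M)\xi,\xi\rangle\le\varepsilon^2/4,$$
so $\|\xi-P\xi\|\le1/4$. In the same way, $\|\xi-Q\xi\|\le1/4$. Thus
$$1=\|\xi\|\le\|\xi-Q\xi\|+\|Q(\xi-P\xi)\|+\|QP\xi\|\le\tfrac12+2^{-d/20},$$
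which is false for $d>20$.
\end{proof}

\subsection{The actions}\label{actions}
We next realize twisted pairs by multipliers. Let $F\times F$ act on the finite set $\cX:=X\times X\times L$, with its uniform measure, by
$$(w,v)(x,y,a):=(wx,\,vy,\,a+[w,x]),$$
and consider the multiplier
$$\omega\big((w,v),(x,y,a)\big):=(-1)^{a\cdot[v,y]}.$$

\begin{lem}\label{model}
\begin{enumerate}
\item For every extension $Y$ of $\cX$, the operators $U_w:=W_{(w,1)}$ and $V_v:=W_{(1,v)}$ form a twisted pair on $L^2(Y)$. Here $\cH_{x,y}$ consists of the functions supported above $\{(x,y)\}\times L$.
\item As $|X|\to\infty$, the actions with multipliers $(\cX,\omega)$ are asymptotically flat.
\end{enumerate}
\end{lem}
\begin{proof}
Let $g=(w',v)$, $h=(w,v')$ and $p=(x,y,a)$. Since $[vv',y]=[v,v'y]+[v',y]$, we have
\begin{equation}\label{defect}
\omega(g,hp)\,\omega(h,p)=(-1)^{[w,x]\cdot[v,v'y]}\,\omega(gh,p).
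\end{equation}
Hence $W_gW_h=(-1)^{[w,x]\cdot[v,v'y]}W_{gh}$ on $\cH_{x,y}$. The sign is trivial when $w=1$ or $v=1$. So $U$ and $V$ are representations, and $U_wV_v=W_{(w,v)}$. Taking $w'=v'=1$ gives (\ref{twist}). This proves (1).

For (2), write $|\cdot|$ for word length, and fix $x$. The vector $[w,x]$ involves at most $|w|$ edges. The vector $[v,v'y]$ is a sum of $|v|$ basis vectors, each of which is an injective function of $y$. So the sign in (\ref{defect}) is nontrivial for at most $|w||v|$ values of $y$, and thus on a subset of $\cX$ of measure at most $|w||v|/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{model} and Proposition \ref{gap}, the sequence $(\cX,\omega)$ is asymptotically flat and, after finitely many terms are discarded, uniformly frustrated. By Theorem \ref{obstruction}, $\PMP_{F\times F}$ has no model companion. Since $F$ embeds in $F_2$, Theorem \ref{ME} gives the same conclusion for $F_2\times F_2$. By Remark \ref{MEexamples}(c) and (d), the conclusion passes to every product of two nonamenable groups. By Remark \ref{MEexamples}(a), it passes to every group containing such a product.
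\end{proof}

The theorem applies, for instance, to the mapping class group of a closed orientable surface of genus at least $2$ and to $\operatorname{Aut}(F_k)$ for $k\ge4$, since these groups contain $F_2\times F_2$. It also has an algorithmic consequence.

\begin{cor}
No algorithm decides, from a finite presentation of $\Gamma$, whether $\PMP_\Gamma$ has a model companion.
\end{cor}
\begin{proof}
The trivial group has this property, and $F_2\times F_2$ embeds in no group that has it. So it is a Markov property, and such properties are undecidable by the Adian--Rabin theorem \cite{Ra}.
\end{proof}

\section{Property (T) and Lattices}
We turn to lattices in Lie groups. Theorem \ref{main} does not apply to $\SL_3(\Z)$, so we need a second source of frustration. Recall that a pair $\Lambda\le\Gamma$ has \emph{relative property (T)} if there are a finite set $S\subseteq\Gamma$ and $\kappa>0$ such that $\max_{s\in S}\|\pi(s)\xi-\xi\|\ge\kappa\|\xi\|$ for every vector $\xi$ of every unitary representation $\pi$ of $\Gamma$ without nonzero $\Lambda$-invariant vectors. The hypothesis of the next theorem is of the kind considered in \cite{ISW}, and the rank one argument in its proof goes back to \cite{NPS}.

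\begin{thm}\label{kazhdan}
Let $\Lambda$ be a normal subgroup of $\Gamma$ with relative property (T), and suppose that the restriction map $H^2(\Gamma,\R)\to H^2(\Lambda,\R)$ is nonzero. Then $\PMP_\Gamma$ has no model companion. This applies to $\Z^2\rtimes\SL_2(\Z)$, and to every group with property (T) and $H^2(\Gamma,\R)\ne0$.
\end{thm}
\begin{proof}
Choose a normalized real $2$-cocycle $c$ on $\Gamma$ and a class $\gamma\in H_2(\Lambda,\Z)$ with $\langle c,\gamma\rangle\ne0$. Choose $\theta_n\to0$ with $e^{i\theta_n\langle c,\gamma\rangle}\ne1$. Then the $\T$-valued cocycles $b_n:=e^{i\theta_nc}$ tend to $1$ pointwise, and none of them is a coboundary on $\Lambda$.

Fix $n$. Define transformations $R_g$ of $\T^\Gamma$ by $(R_gu)(h)=b_n(g,g^{-1}h)\,u(g^{-1}h)$. They preserve Haar measure, commute with scalars, and satisfy $R_gR_h=b_n(g,h)R_{gh}$. So they induce an action of $\Gamma$ on $X_n:=\T^\Gamma/\T$. Identify $X_n$ with $\{u:u(1)=1\}$, and define $\omega_n$ by $R_gu=\omega_n(g,u)\,(gu)$. Then
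$$\omega_n(g,hu)\,\omega_n(h,u)=b_n(g,h)\,\omega_n(gh,u),$$
so the sequence $(X_n,\omega_n)$ is asymptotically flat.

On any extension $Y$ of $X_n$ we have $W_gW_h=b_n(g,h)W_{gh}$. Conjugation by the $W_g$ is therefore a unitary representation of $\Gamma$ on the Hilbert--Schmidt operators on $L^2(Y)$. Suppose that a unit vector $f$ satisfies $\|W_sf-f\|\le\kappa/10$ for all $s\in S$. The rank one projection $p$ onto $f$ is then moved by at most $\kappa/5$ by each $s\in S$. Let $T$ be the orthogonal projection of $p$ onto the space of $\Lambda$-invariant operators. Since $\Lambda$ is normal, this space and its orthogonal complement are $\Gamma$-invariant. Relative property (T) gives $\|T-p\|_{\mathrm{HS}}\le1/5$. The operator $T$ is self-adjoint, so it has exactly one eigenvalue above $1/2$, counted with multiplicity. The corresponding line is invariant under $W_l$ for all $l\in\Lambda$. This makes $b_n$ a coboundary on $\Lambda$, a contradiction. Hence the sequence is uniformly frustrated, and Theorem \ref{obstruction} applies.

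For a group with property (T), take $\Lambda=\Gamma$. The pair $\Z^2\le\Z^2\rtimes\SL_2(\Z)$ has relative property (T) \cite[Section 4.2]{BHV}. The cocycle $c((a,g),(a',g'))=\det(a,ga')$ is not symmetric on $\Z^2$, so its restriction is not a coboundary.
\end{proof}

Combining the two constructions, we can treat all lattices of higher rank, uniform or not, irreducible or not.

\begin{thm}\label{lattices}
Let $\Gamma$ be a lattice in a connected semisimple linear Lie group $G$ of real rank at least $2$. Then $\PMP_\Gamma$ has no model companion.
\end{thm}
\begin{proof}
A noncompact simple real Lie algebra contains $\mathfrak{sl}_2(\R)$. If its real rank is at least $2$, it contains $\mathfrak{sl}_3(\R)$ or $\mathfrak{sp}_4(\R)$ \cite[I.1.6]{Ma}, and the latter contains $\mathfrak{sl}_2(\R)\times\mathfrak{sl}_2(\R)$. So the Lie algebra of $G$ contains $\mathfrak{sl}_3(\R)$ or $\mathfrak{sl}_2(\R)\times\mathfrak{sl}_2(\R)$. As $G$ is linear, the inclusion integrates to a homomorphism from $\SL_3(\R)$ or $\SL_2(\R)\times\SL_2(\R)$ into $G$, with finite central kernel and closed image. Hence $G$ has a discrete subgroup isomorphic to $\Z^2\rtimes\SL_2(\Z)$ or to $F_2\times F_2$. By Remark \ref{MEexamples}(b), this is an ME subgroup of $\Gamma$. The result follows from Theorems \ref{main}, \ref{kazhdan} and \ref{ME}.
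\end{proof}

These results do not characterize the groups for which a model companion exists. The following question remains.

\begin{prob}
If $\PMP_\Gamma$ has a model companion, must $\Gamma$ be approximately treeable in the sense of \cite{GST}? Can $\Gamma$ be an infinite group with property (T)?
\end{prob}

\section{Appendix}
Proposition \ref{gap} concerns arbitrary Hilbert spaces, and so it has a consequence outside model theory. A unital $C^*$-algebra has the \emph{local lifting property} (LLP) if every unital completely positive (u.c.p.) map from it to a quotient $\mathcal B/\mathcal J$ has, on each finite-dimensional operator subsystem, a u.c.p.\ lift to $\mathcal B$. Ioana, Spaas and Wiersma \cite{ISW} showed that the LLP fails for the full $C^*$-algebras of $\Z^2\rtimes\SL_2(\Z)$ and $\SL_3(\Z)$. The case of $F_2\times F_2$ is a well-known question (see \cite{Oz, ISW}), and we are not aware of an earlier answer. The dilation argument below is that of \cite{ISW}, with Proposition \ref{gap} in place of relative property (T).

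\begin{thm}
If $\Gamma$ contains $F_2\times F_2$, then the full group $C^*$-algebra $C^*(\Gamma)$ does not have the LLP.
\end{thm}
\begin{proof}
The LLP passes from $C^*(\Gamma)$ to the $C^*$-algebra of any subgroup, because the latter is the range of a conditional expectation. So it is enough to treat $\Gamma=F\times F$. Suppose that $C^*(\Gamma)$ has the LLP.

Let $\cX_j$ be a sequence of the finite actions of Section \ref{actions} with $|\cX_j|\to\infty$, and let $W^j_g$ be the corresponding unitaries on $\ell^2(\cX_j)$. Let $\mathcal B=\prod_jB(\ell^2(\cX_j))$. Let $\mathcal J$ be the ideal of sequences that tend to $0$ in the norm $\|T\|_2=\tr(T^*T)^{1/2}$, where $\tr$ is the normalized trace. By Lemma \ref{model}(2), the map $g\mapsto(W^j_g)_j$ induces a $*$-homomorphism $C^*(\Gamma)\to\mathcal B/\mathcal J$. Lift it on the operator system spanned by $1$, the twelve generators of $\Gamma$ and their inverses. By Arveson's extension theorem, we get u.c.p.\ maps $\phi_j:C^*(\Gamma)\to B(\ell^2(\cX_j))$ with $\|\phi_j(g)-W^j_g\|_2\to0$ for each generator $g$. By Stinespring's theorem, $\phi_j(g)=J_j^*\rho_j(g)J_j$, where $\rho_j$ is a unitary representation of $\Gamma$ on a Hilbert space $\mathcal K_j$ and $J_j:\ell^2(\cX_j)\to\mathcal K_j$ is an isometry.

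Fix $j$. Let $(U,V)$ be the twisted pair on $\ell^2(\cX_j)$ given by Lemma \ref{model}(1), and let $p_{x,y}$ be the projections onto its summands. On the space $\cH'$ of Hilbert--Schmidt operators from $\ell^2(\cX_j)$ to $\mathcal K_j$, define
$$U'_wT:=\rho_j(w,1)\,T\,U_w^{-1},\qquad V'_vT:=\rho_j(1,v)\,T\,V_v^{-1},$$
and let $\cH'_{x,y}:=\{T:T=Tp_{x,y}\}$. Since $\rho_j(w,1)$ and $\rho_j(1,v)$ commute, $(U',V')$ is again a twisted pair. The unit vector $\xi_j=|\cX_j|^{-1/2}J_j$ satisfies
$$\langle U'_s\xi_j,\xi_j\rangle=\tr\big(\phi_j(s,1)\,U_s^{-1}\big)\longrightarrow1\qquad(s\in S)$$
as $j\to\infty$, and similarly for $V'_s$. This contradicts Proposition \ref{gap}.
\end{proof}

\end{document}
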